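\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\e}{\varepsilon}
\newcommand{\Lap}{\Delta}
\newcommand{\del}{\partial}
\newcommand{\re}{{\rm Re}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem*{main}{Theorem}

\begin{document}

\title[Shortest Paths]
{Shortest Paths in the Group of Periodic Area-Preserving Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Arnold's least action problem for an ideal fluid in the group of area-preserving diffeomorphisms of the plane that differ from the identity by a periodic map. For every end configuration, with no smallness assumption, we show that each minimizing sequence has a subsequence converging to a path of measure-preserving maps. The velocity of this path is a weak solution of the Euler equation with constant energy and bounded variation. The proof rests on the observation that Lagrangian mean curvature flow is a contraction for Arnold's metric.

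\smallskip\noindent
{\bf Keywords.} Groups of diffeomorphisms, Euler equation, least action principle, Lagrangian mean curvature flow, Hofer norm.
\end{abstract}

\maketitle

\addtocounter{section}{-1}
\section{Introduction}

Since the work of V.\ Arnold \cite{A}, the Euler equation for an ideal fluid has been understood as the geodesic equation on a group of volume-preserving diffeomorphisms. Two basic questions go with a geodesic equation. The first is the initial-value problem. It was treated in these terms by Ebin \& Marsden \cite{EM} on compact manifolds, by Cantor \cite{C} on $\RR^d$, and by McOwen \& Topalov \cite{MT}, \cite{MT2}, whose groups consist of maps
\begin{equation}\label{Id+f}
\phi=Id+f
\end{equation}
with $f$ bounded but not necessarily decaying. The second is the {\it two-point problem}: given $\phi$, find a motion of least action that carries each particle $x$ to $\phi(x)$. The inverse function theorem produces a geodesic ending at $\phi$ when $f$ is small in a strong norm. In three dimensions one cannot expect a shortest path in general: Shnirelman \cite{Sh1} found a diffeomorphism of the cube for which the least action is not attained. His construction has no planar analog, and the existence of a shortest path in two dimensions is a long-standing problem; see \cite[Ch.\ IV]{AK} and \cite{KMS}.

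In this paper we solve the two-dimensional problem, in a class of flows that allows vortex sheets, when $f$ in (\ref{Id+f}) is periodic. Let $\D$ be the group of these area-preserving diffeomorphisms, and let $\TT=\RR^2/\ZZ^2$. A path $\eta(t)$, $0\leq t\leq 1$, in $\D$ has velocity $u=\del_t\eta\circ\eta^{-1}$ and {\it action}
\begin{equation}\label{action}
\A(\eta)=\int_0^1\!\!\int_{\TT}|u(t,y)|^2\,dy\,dt.
\end{equation}
The difficulty is that (\ref{action}) controls no derivative of $u$ or of $\eta$, so it gives no compactness by itself.

In Section 1 we set up the group and collect some facts about a class of linear parabolic equations. In Section 2 we deform a diffeomorphism by using its angle of rotation as a stream function. This moves its graph by mean curvature, and we show that it never increases the action of a path. We also need a perturbation of this flow, whose global existence is proved in the Appendix.

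In Section 3 we state two estimates, which are proved in Sections 4 and 5. The first says that a perturbation of size $\e$ in the Hofer norm, however wild, can lower the least action by at most a constant times $\e$. The second says that the velocity of a nearly minimizing path is nearly of bounded variation. They yield our main result:

\begin{main}
Let $\phi\in\D$, and let $\eta_n$ be smooth paths from $Id$ to $\phi$ whose actions tend to the infimum. Along a subsequence, the velocities converge strongly in $L^2$ to a weak solution $u$ of the Euler equation. This solution has constant energy, it belongs to $L^2((0,1);BV(\TT))$, and its vorticity is a measure of uniformly bounded mass. The paths $\eta_n$ converge in measure to the Lagrangian flow $\eta$ of $u$. In particular $\eta(1)=\phi$, and the action of $\eta$ equals the infimum.
\end{main}

Thus any two smooth configurations of a periodic planar fluid are joined by a shortest path. This path is a deterministic flow of measure-preserving maps and satisfies the Euler equation with no Reynolds stress. We do not prove that it is smooth or unique; see Remark \ref{re:open}.

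The closest earlier existence results for large data concern the relaxed problem of Brenier \cite{B1}, \cite{B2}, studied further by Ambrosio \& Figalli \cite{AF}. There particles may split and cross, and the velocity is in general multi-valued. In two dimensions the relaxed problem is a different problem. It ignores the braiding of trajectories, which is responsible for the infinite diameter of the group, and its solutions cannot in general be approximated by smooth flows (Eliashberg \& Ratiu \cite{ER}, Shnirelman \cite{Sh2}). Shnirelman has proposed to retain this information by means of generalized braids. In the smooth category, Ebin, Misio\l ek \& Preston \cite{EMP} showed that the two-dimensional exponential map is Fredholm; its surjectivity is listed as open in \cite{KMS}.

Several of our tools come from elsewhere. Mean curvature flow of area-preserving maps was studied by Wang \cite{W} and Smoczyk \cite{Sm}. The inequality behind the contraction property is the classical one of Cordes \cite{Co}. Testing a minimizer against an auxiliary flow is the ``flow interchange'' technique of Matthes, McCann \& Savar\'e \cite{MMS}. Lemma \ref{le:delay} is a relative of the delayed regularity found by Sobnack \& Topping \cite{ST} for graphical curve shortening, though the proof is different. To our knowledge, the contraction property and its use in the two-point problem are new.

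\section{Periodic Diffeomorphisms of $\RR^2$}

``Periodic'' always means $\ZZ^2$-periodic. Unmarked integrals and the norms $\|\cdot\|_p$ are taken over $\TT$, while $\|\cdot\|$ is the norm of $L^2((0,1)\times\TT)$. We write $\nabla^\perp=(-\del_2,\del_1)$, and $\Pi_N$ denotes the projection onto the Fourier modes $j\in\ZZ^2$ with $|j|\leq N$. Except in the Appendix, $C$ denotes absolute constants.

\begin{definition}
A {\rm path} is a smooth map $\eta:[0,1]\times\RR^2\to\RR^2$ such that each $\eta(t)$ is an area-preserving diffeomorphism of the form (\ref{Id+f}) with $f$ periodic. The group $\D$ consists of the endpoints of paths that start at $Id$.
\end{definition}

\noindent
The velocity of a path is periodic and divergence-free. So $u=\nabla^\perp\psi$, where $\psi(t,\cdot)$ is the sum of a linear function and a periodic function. We call smooth functions of this form {\it stream functions}. For $\phi,\phi'\in\D$, define
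\[
d(\phi,\phi')^2=\inf\{\A(\eta):\eta(0)=\phi,\ \eta(1)=\phi'\},\qquad \ell(\phi)=d(Id,\phi).
\]
By reparameterization, $d$ is also the infimum of the lengths $\int_0^1\|u(t)\|_2\,dt$, so it satisfies the triangle inequality.

We shall also use the {\it Hofer norm} \cite{H}, in the form
\[
\|g\|_H=\inf\int_0^1\|k(\tau)\|_\infty\,d\tau .
\]
Here the infimum is over paths from $Id$ to $g$ with a periodic stream function $k$. If $\|g\|_H<\e$, a reparameterization gives such a path with $|k|\leq\e$ everywhere. The only other property we need is elementary:

\begin{lemma}\label{le:Hofer}
Let $\eta$ and $\hat\eta$ start at $Id$ and have stream functions $\psi$ and $\psi-r$, where $r$ is periodic. Then $g=\hat\eta(1)^{-1}\circ\eta(1)$ satisfies $\|g\|_H\leq\int_0^1\|r(t)\|_\infty dt$.
\end{lemma}

\noindent{\bf Proof.} By the chain rule, the path $\hat\eta(t)^{-1}\circ\eta(t)$ has the stream function $r(t,\hat\eta(t,\cdot))$. \hfill$\Box$

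\medskip
Next we introduce a class of second-order operators. For a stream function $\psi$ and a complex-valued function $\nu$ with $|\nu|<1$, let
\begin{equation}\label{def:L}
\begin{gathered}
\alpha=\tfrac12\Lap\psi,\qquad \sigma=\tfrac12(\psi_{11}-\psi_{22})+i\psi_{12},\\
L_\nu\psi=\alpha+\re(\nu\sigma),\qquad Q_\nu(\psi)=(L_\nu\psi)^2+|\sigma|^2-(\re\nu\sigma)^2 .
\end{gathered}
\end{equation}
Thus $L_\nu=A^{ij}\del_i\del_j$, where the symmetric matrix $A$ has eigenvalues $\frac12(1\pm|\nu|)$. In particular, $A$ is positive and has trace one.

\begin{lemma}\label{le:Cordes}
$Q_\nu$ is a nonnegative quadratic form in $D^2\psi$, and
\begin{enumerate}
\item[(a)] $\int\Lap\psi\,L_\nu\psi=\int Q_\nu(\psi)$;
\item[(b)] $Q_\nu(\psi)\geq(L_\nu\psi)^2+(1-|\nu|^2)|\sigma|^2$;
\item[(c)] $|\sigma|\leq|\alpha|+\sqrt{2Q_\nu(\psi)}$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} Let $\gamma=\re(\nu\sigma)$. Since $\alpha^2-|\sigma|^2=\det D^2\psi$, we have $2\alpha(\alpha+\gamma)=Q_\nu(\psi)+\det D^2\psi$. The determinant integrates to zero because $\nabla\psi$ is periodic, which gives (a). Part (b) is clear, and (c) follows from
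$|\sigma|\leq|\gamma|+(|\sigma|^2-\gamma^2)^{1/2}$ and $|\gamma|\leq|\alpha|+|\alpha+\gamma|$. \hfill$\Box$

\medskip
Now suppose $\nu=\nu(s,y)$ is smooth and periodic in $y$, with $|\nu|<1$. Let $T_s\psi$ denote the solution of $\del_s\psi=L_\nu\psi$ with initial value $\psi$; the linear part of $\psi$ is unchanged by $T_s$. It is essential that the following estimates do not depend on $\nu$.

\begin{lemma}\label{le:T}
Let $\psi$ be a stream function and let $r$ be smooth and periodic.
\begin{enumerate}
\item[(a)] $\|\nabla T_s\psi\|_2\leq\|\nabla\psi\|_2$ and $\|T_s\psi-\psi\|_2^2\leq s\,\|\nabla\psi\|_2^2$.
\item[(b)] $\|T_sr\|_\infty\leq\|r\|_\infty$.
\item[(c)] If $\Pi_Nr=0$, $N\geq1$, and $0<s\leq1$, then $\|T_sr\|_\infty\leq Cs^{-1/4}N^{-1/2}\|\nabla r\|_2$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} By Lemma \ref{le:Cordes},
\[
\frac{d}{ds}\|\nabla T_s\psi\|_2^2=-2\int Q_\nu(T_s\psi)\leq-2\,\|\del_sT_s\psi\|_2^2,
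\]
and (a) follows. Part (b) is the maximum principle.

To prove (c), fix $s$ and $y_0$. By the maximum principle, $T_sr(y_0)=\int r\,dp$ for a probability measure $p$ on $\TT$. The function $w=s^{-1/2}e^{-|y|^2/4s}$ satisfies
\[
L_\nu w=\Big(-\frac1{2s}+\frac{A^{ij}y_iy_j}{4s^2}\Big)w\leq\del_sw,
\]
and so do its translates in $s$ and $y$. We shift $s$ by $\rho^2\leq1$, sum over the lattice, and apply the comparison principle. This gives, for every $y'$,
\[
\int\sum_{j\in\ZZ^2}e^{-|y-y'-j|^2/4\rho^2}\,dp(y)\leq C\rho\,s^{-1/2}.
\]
Integrating against $dp(y')$ and using Poisson summation with $\rho=1/R$, we find
$\sum_{|j|\leq R}|\hat p(j)|^2\leq CRs^{-1/2}$ for $R\geq1$. Summation over dyadic shells gives
$\sum_{|j|>N}|j|^{-2}|\hat p(j)|^2\leq CN^{-1}s^{-1/2}$. Now (c) follows from the Cauchy-Schwarz inequality. \hfill$\Box$

\section{A Parabolic Flow on the Group $\D$}

For $\phi\in\D$, identify $\RR^2$ with the complex plane, write $z=x_1+ix_2$, and let $a=\del_z\phi$ and $b=\del_{\bar z}\phi$. Preservation of area means $|a|^2-|b|^2=1$, and $2|a|$ is the sum of the singular values of $D\phi$. Define
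\begin{equation}\label{def:theta}
\theta=\arg a,\qquad \nu=\bar b/a,\qquad\hbox{so that}\quad 1-|\nu|^2=|a|^{-2}.
\end{equation}
Thus $\theta$ is the angle of the rotation in the polar decomposition of $D\phi$. Since $\phi$ is joined to $Id$, it is a smooth periodic function, determined up to an additive constant.

We regard functions of the label $x$ also as functions of the position $y=\phi(x)$. The operators $\nabla$, $\Lap$ and $L_\nu$ always act in $y$, and a dot denotes a $t$-derivative at fixed $x$. With this convention, let
\[
M(\phi)=\|\nabla\theta\|_2 .
\]

Fix a smooth function $Z$ with $0\leq Z\leq1$ and $|Z'|\leq2$, equal to $1$ on $[1,2]$ and to $0$ on $[3,\infty)$. Given a smooth function $\beta(s,x)$, periodic in $x$, with $|\beta|\leq1/30$, we consider the equation
\begin{equation}\label{flow}
\del_s\phi=(\nabla^\perp h)\circ\phi,\qquad h=\theta+\beta\,Z(|a|).
\end{equation}
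The basic case is $\beta=0$. Let
\begin{equation}\label{def:nutilde}
\tilde\nu=\nu\,\big(1+i\beta\,|a|\,Z'(|a|)\big).
\end{equation}
Since $\beta^2|a|^4Z'(|a|)^2\leq\frac12$, we have
\begin{equation}\label{est:nutilde}
1-|\tilde\nu|^2\geq\tfrac12|a|^{-2}.
\end{equation}

\begin{lemma}\label{le:hdot}
Along any path with stream function $\psi$, and with $\beta$ allowed to depend on $t$, we have $\dot h=L_{\tilde\nu}\psi+\dot\beta\,Z(|a|)$.
\end{lemma}

\noindent{\bf Proof.} Let $w=y_1+iy_2$. In complex notation $u=2i\,\del_{\bar w}\psi$, so $\del_wu=i\alpha$ and $\del_{\bar w}u=i\sigma$. Applying $\del_z$ to $\dot\eta=u\circ\eta$ gives $\dot a=i\alpha a+i\sigma\bar b$, that is, $\dot a/a=i(\alpha+\nu\sigma)$. The imaginary part of this is $\dot\theta=L_\nu\psi$. The real part says that the $t$-derivative of $\log|a|$ is $\re(i\nu\sigma)$. The lemma follows from (\ref{def:nutilde}). \hfill$\Box$

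\begin{lemma}\label{le:linearized}
{\rm (a)} Let $\eta(t,s)$ be a smooth family of solutions of (\ref{flow}), where $\beta$ may depend on $t$. Any stream function of the path $\eta(\cdot,0)$ extends to stream functions $\psi$ of the paths $\eta(\cdot,s)$ that satisfy
\begin{equation}\label{eq:psi}
\del_s\psi=L_{\tilde\nu}\psi+\dot\beta\,Z(|a|).
\end{equation}
{\rm (b)} Let $\phi(s)$ be a smooth solution of (\ref{flow}) and let $\xi=\phi^{-1}$. Then, as functions of $(s,y)$,
\begin{equation}\label{eq:h-xi}
\del_sh=L_{\tilde\nu}h+Z(|a|)\,(\del_s\beta)(s,\xi),\qquad
\del_s\xi=L_{\tilde\nu}\xi-Z(|a|)\,(\nabla_x^\perp\beta)(s,\xi).
\end{equation}
\end{lemma}

\noindent{\bf Proof.} (a) Let $X=\nabla^\perp h$. Equality of the mixed derivatives of $\eta$ gives
\[
\del_su=\del_tX+u\cdot\nabla X-X\cdot\nabla u=\nabla^\perp(\del_th+u\cdot\nabla h)=\nabla^\perp\dot h.
\]
So we may define $\psi$ by $\del_s\psi=\dot h$ and apply Lemma \ref{le:hdot}.

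(b) Since $X\cdot\nabla h=0$, the $s$-derivatives of $h$ at fixed $x$ and at fixed $y$ agree. The first equation is therefore Lemma \ref{le:hdot} for the path $s\mapsto\phi(s)$. For the second, observe that $\nabla^\perp\xi_1=\del\phi/\del x_2$. Hence $\xi_1$ is the stream function at $t=0$ of the path $t\mapsto\phi(s,x+te_2)$, and
\[
\del_s\xi_1=-\nabla^\perp h\cdot\nabla\xi_1=\nabla^\perp\xi_1\cdot\nabla h=\del h/\del x_2.
\]
The right side is $\dot h$ for this path, with $\beta$ replaced by $\beta(s,x+te_2)$. Lemma \ref{le:hdot} now gives the equation for $\xi_1$. The same argument applies to $-\xi_2$, with $e_1$ in place of $e_2$. \hfill$\Box$

\begin{proposition}\label{pr:global}
Let $\beta$ be given for $0\leq s\leq S$. For every initial value in $\D$, equation (\ref{flow}) has a unique smooth solution on $[0,S]$. It depends smoothly on any parameters on which $\beta$ and the initial value depend smoothly.
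\end{proposition}

\noindent
The proof is in the Appendix; for $\beta=0$ the result is due to Wang \cite{W}. We write $P_s\phi$ for the solution with $\beta=0$ and initial value $\phi$. Clearly $P_sId=Id$. If a path $\eta$ has stream function $\psi$, then by (\ref{eq:psi}) the path $P_s\eta$ has stream function $T_s\psi$. Here, for each $t$, the operator $T_s$ is formed with the coefficient $\nu$ of $P_s\eta(t)$.

\begin{corollary}\label{co:contraction}
For $\phi,\phi'\in\D$ and $s\geq0$ we have
\[
d(P_s\phi,P_s\phi')\leq d(\phi,\phi'),\qquad M(P_s\phi)\leq M(\phi),\qquad d(\phi,P_s\phi)\leq s\,M(\phi).
\]
In particular,
\begin{equation}\label{est:ell}
\ell(\phi)^2-2s\,\ell(\phi)M(\phi)\leq\ell(P_s\phi)^2\leq\ell(\phi)^2 .
\end{equation}
\end{corollary}

\noindent{\bf Proof.} By Lemma \ref{le:T}(a), $\A(P_s\eta)\leq\A(\eta)$ for every path, which gives the first inequality. The second follows from the same lemma and the equation for $h=\theta$ in (\ref{eq:h-xi}). The third follows because $s\mapsto P_s\phi$ has speed $M(P_s\phi)$. Finally, these give $\ell(\phi)-sM(\phi)\leq\ell(P_s\phi)\leq\ell(\phi)$, and hence (\ref{est:ell}). \hfill$\Box$

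\medskip
We close this section with the geometric meaning of $P_s$. The matrix $A$ of $L_\nu$ equals $(I+D\xi^TD\xi)^{-1}$. Indeed, for $D\phi={\rm diag}(\lambda,\lambda^{-1})$ both matrices equal $(1+\lambda^2)^{-1}{\rm diag}(\lambda^2,1)$, and both transform in the same way under rotations. So $A$ is the inverse of the metric induced on the graph
\[
\Sigma_s=\{(\xi(s,y),y):y\in\RR^2\}\subset\RR^4,
\]
and the equation $\del_s\xi=L_\nu\xi$ says that $\Sigma_s$ moves by mean curvature. The area element is $d\mu=2|a|\,dy$.

Let $\Lap_\Sigma$ be the Laplacian of $\Sigma_s$, and let $\del_s^\perp$ be the derivative along the normal motion. Since $\del_s^\perp y=\Lap_\Sigma y$, any function $k(s,y)$ satisfies
\begin{equation}\label{eq:heat}
(\del_s^\perp-\Lap_\Sigma)k=\del_sk-L_\nu k .
\end{equation}
We shall use two known facts. The first is Wang's pointwise identity \cite{W}
\begin{equation}\label{eq:Wang}
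(\del_s^\perp-\Lap_\Sigma)\,|a|^{-1}=|a|^{-1}\big(2|{\rm II}|^2-|H|^2\big)\geq0,
\end{equation}
where ${\rm II}$ is the second fundamental form and $H$ is the mean curvature vector. The second is the weighted form of Huisken's monotonicity formula \cite{Hu}, \cite{EH}. If $F\geq0$ is smooth and periodic with $(\del_s^\perp-\Lap_\Sigma)F\leq0$, then for $s_1<s_2$ and $Y_0\in\Sigma_{s_2}$,
\begin{equation}\label{eq:Huisken}
F(s_2,Y_0)\leq\frac1{4\pi(s_2-s_1)}\int_{\Sigma_{s_1}}F\,e^{-|Y-Y_0|^2/4(s_2-s_1)}\,d\mu(Y).
\end{equation}

\section{Shortest Paths in $\D$}

In this section we state the two main estimates and derive the existence of shortest paths from them. The estimates themselves are proved in the next two sections. The first concerns the effect of moving the starting point.

\begin{proposition}\label{pr:stability}
There is an absolute constant $C_0\geq2$ such that, with
\[
\Lambda(\phi)=C_0\big(1+\ell(\phi)M(\phi)\big),
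\]
all $\phi,g\in\D$ satisfy
\begin{equation}\label{est:stability}
d(Id,\phi)^2\leq d(g,\phi)^2+\Lambda(\phi)\,\|g\|_H .
\end{equation}
\end{proposition}

\noindent
This does not follow from the triangle inequality, since $d(Id,g)$ can be large while $\|g\|_H$ is small; a rapidly oscillating shear is an example. The second estimate concerns paths that are nearly shortest.

\begin{proposition}\label{pr:compactness}
Let $\eta$ be a path from $Id$ to $\phi$ with velocity $u=\nabla^\perp\psi$. Write $\ell=\ell(\phi)$ and $\Lambda=\Lambda(\phi)$, and suppose $\A(\eta)\leq\ell^2+\kappa$ with $0<\kappa\leq1$.
\begin{enumerate}
\item[(a)] For every smooth $r(t,y)$, periodic in $y$, we have
\[
\|u-\nabla^\perp r\|^2\geq\ell^2-\Lambda\int_0^1\|r(t)\|_\infty\,dt.
\]
\item[(b)] For $N\geq1$ we have $\|u-\Pi_Nu\|^2\leq2\kappa+C\Lambda^2N^{-2/3}$.
\item[(c)] Let $m(t)\geq0$ be smooth with $\int_0^1m^2\,dt\leq1$. There is a function $\zeta$ such that $\zeta-\psi\in L^2((0,1);H^2(\TT))$ and
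\[
\|\zeta-\psi\|\leq\kappa+\sqrt{\kappa\,\A(\eta)},\qquad\int_0^1m(t)\,\|D^2\zeta(t)\|_1\,dt\leq C\Lambda .
\]
\end{enumerate}
\end{proposition}

To pass from velocities to particles we use Ambrosio's theorem \cite{Am}; see \cite{AC} for unbounded fields. Let $u\in L^1((0,1);BV(\TT))$ be divergence-free. Then there is a map $\eta$, unique up to null sets, with two properties. For a.e.\ $x$, the curve $\eta(\cdot,x)$ is absolutely continuous and solves $\dot\eta=u(t,\eta)$ with $\eta(0,x)=x$. Each $\eta(t)$ induces a measure-preserving, a.e.\ invertible map of $\TT$. We call $\eta$ the {\it Lagrangian flow} of $u$. Moreover, if smooth divergence-free fields converge to $u$ in $L^1$, then their flows $\eta_n$ satisfy $\sup_t|\eta_n(t,\cdot)-\eta(t,\cdot)|\to0$ in measure.

\begin{theorem}\label{th:main}
Let $\phi\in\D$, and write $\ell=\ell(\phi)$ and $\Lambda=\Lambda(\phi)$. Let $\eta_n$ be paths from $Id$ to $\phi$ with velocities $u_n$ and with $\A(\eta_n)\to\ell^2$. Then a subsequence of $u_n$ converges in $L^2((0,1)\times\TT)$ to a divergence-free field $u$ with the following properties.
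\begin{enumerate}
\item[(a)] $\|u(t)\|_2=\ell$ for a.e.\ $t$. For every smooth, periodic, divergence-free $v$ supported in $0<t<1$,
\begin{equation}\label{eq:Euler}
\int_0^1\!\!\int u\cdot(\del_tv+u\cdot\nabla v)\,dy\,dt=0.
\end{equation}
\item[(b)] For a.e.\ $t$, the vorticity of $u(t)$ is a measure on $\TT$ of total variation at most $\Lambda/2$. Moreover, $u\in L^2((0,1);BV(\TT))$, with
\[
\int_0^1\big(|Du(t)|(\TT)\big)^2\,dt\leq C\Lambda^2.
\]
\item[(c)] Let $\eta$ be the Lagrangian flow of $u$. Then $\sup_t|\eta_n-\eta|\to0$ in measure along the subsequence, $\eta(1)=\phi$ a.e., and $\int_0^1\!\int|\dot\eta|^2\,dx\,dt=\ell^2$.
\end{enumerate}
\end{theorem}

\noindent{\bf Proof.} Pass to a subsequence with $u_n\rightharpoonup u$ in $L^2$. We use the following variation. Let $v(t,y)$ be smooth, periodic and divergence-free, with $v(0)=v(1)=0$. Let $\Phi(t)$ be the time-one map of the autonomous field $v(t,\cdot)$. Then $\Phi(t)\circ\eta_n(t)$ is a path from $Id$ to $\phi$. Changing variables by $\eta_n(t)$, we obtain
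\begin{equation}\label{est:variation}
\|\del_t\Phi+D\Phi\,u_n\|^2\geq\ell^2 .
\end{equation}

We first show that the convergence is strong. By Proposition \ref{pr:compactness}(b), it suffices to show that $\Pi_Nu_n\to\Pi_Nu$ for each $N$. Choose smooth divergence-free fields $w_n=\Pi_Nw_n$ converging to $\Pi_Nu$ in $L^2$. Then $o_n=\Pi_Nu_n-w_n$ tends weakly to zero. Let
\[
v_n(t)=t\int_0^1o_n\,dt'-\int_0^to_n\,dt'.
\]
Only finitely many modes are involved, so $v_n\to0$ uniformly in $t$, together with all its $y$-derivatives. The corresponding maps $\Phi_n$ therefore satisfy $D\Phi_n\to I$ uniformly and $\|\del_t\Phi_n+o_n\|\to0$. The inner product of $u_n$ and $o_n$ is $\|o_n\|^2+o(1)$, so (\ref{est:variation}) gives
\[
\ell^2\leq\|u_n-o_n\|^2+o(1)=\ell^2-\|o_n\|^2+o(1).
\]
Hence $o_n\to0$. This proves that $u_n\to u$ in $L^2$, and in particular $\|u\|=\ell$.

(a) For a fixed $v$, let $n\to\infty$ in (\ref{est:variation}) to obtain $\|\del_t\Phi+D\Phi\,u\|^2\geq\|u\|^2$. Replacing $v$ by $\lambda v$ and differentiating at $\lambda=0$ gives (\ref{eq:Euler}). Each $\eta_n$ has length at least $\ell$, so $\int_0^1\|u(t)\|_2\,dt\geq\ell=\|u\|$. This is the case of equality in the Cauchy-Schwarz inequality, so $\|u(t)\|_2=\ell$ for a.e.\ $t$.

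(b) Let $n\to\infty$ in Proposition \ref{pr:compactness}(a), replace $r$ by $\lambda r$, and let $\lambda\to0$ from either side. We find
\[
\Big|\int_0^1\!\!\int u\cdot\nabla^\perp r\,dy\,dt\Big|\leq\frac\Lambda2\int_0^1\|r(t)\|_\infty\,dt,
\]
which is the statement about the vorticity.

Next fix $m$, and let $\zeta_n$ be given by Proposition \ref{pr:compactness}(c) with $\kappa=\kappa_n\to0$. Then $\nabla^\perp\zeta_n\to u$ as distributions. For any nonnegative mollifier $\varrho$ in $y$, it follows that $\int_0^1m\,\|D(\varrho*u)\|_1\,dt\leq C\Lambda$. Since $m$ is arbitrary, $\int_0^1\|D(\varrho*u)\|_1^2\,dt\leq C\Lambda^2$. We conclude by Fatou's lemma as $\varrho$ tends to the Dirac mass.

(c) By (b), Ambrosio's theorem applies and gives the convergence of $\eta_n$. Since $\eta_n(1)=\phi$, we have $\eta(1)=\phi$ a.e. Since $\eta(t)$ preserves measure, $\|\dot\eta\|=\|u\|=\ell$. \hfill$\Box$

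\begin{remark}
Theorem \ref{th:main} also solves the problem for diffeomorphisms of the torus itself. A path on $\TT$ from $Id$ to a given map lifts to a path in $\D$ from $Id$ to $\phi+j$, where $\phi$ is a fixed lift and $j\in\ZZ^2$. Its action is at least $|j+\int(\phi-Id)|^2$, so only finitely many $j$ occur along a minimizing sequence.
\end{remark}

\begin{remark}\label{re:open}
If $u$ is smooth, then $\eta$ is a shortest path within $\D$. However, Theorem \ref{th:main}(b) does not exclude vortex sheets, and we do not know whether they occur. So surjectivity of the smooth exponential map remains open. Our proof also uses the finite area of $\TT$, in (\ref{est:growth}) below, and does not cover the non-periodic groups of \cite{MT}.
\end{remark}

\section{Proof of the Stability of the Distance (Proposition \ref{pr:stability})}

The idea is to run the flow for a time comparable to $\|g\|_H$, and to use the term $\beta Z$ in (\ref{flow}) to steer the starting point to $Id$. This term acts only where the differential is of moderate size. So we first show that $P_s$ makes a map with small Hofer norm Lipschitz, after a delay comparable to that norm. No bound on the derivatives of the initial map is involved.

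\begin{lemma}\label{le:delay}
There is an absolute constant $K\geq30$ with the following property. Let $g_\tau$, $0\leq\tau\leq1$, be a path with $g_0=Id$ that has a periodic stream function $k$ with $|k|\leq\e$. Then $P_sg_\tau$ satisfies $|a|\leq2$ for all $\tau$ and all $s\geq K\e$.
\end{lemma}

\noindent{\bf Proof.} Extend $k$ to $s>0$ by $\del_sk=L_\nu k$. Then $k(\cdot,s)$ is a stream function of the path $\tau\mapsto P_sg_\tau$, and $|k|\leq\e$ by Lemma \ref{le:T}(b). Let $\Sigma=\Sigma_{\tau,s}$ be the graph of $P_sg_\tau$. By (\ref{eq:heat}), $k$ solves the heat equation on $\Sigma$.

As $\tau$ varies, $\Sigma$ is moved by the vector field $(0,\nabla^\perp k)$. This is the image of the ambient gradient $(0,\nabla k)$ under the isometry $(x',y')\mapsto(-x'^\perp,y'^\perp)$. Because area is preserved, that isometry exchanges the tangent and normal planes of $\Sigma$. Hence the normal velocity $V$ in the $\tau$-direction satisfies $|V|=|\nabla_\Sigma k|$.

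Fix $y_0\in\RR^2$ and $S\geq4\e$. Let
\[
\chi(y)=\exp\big(-\sqrt{1+|y-y_0|^2/S}\,\big),
\]
so that $|\nabla\chi|\leq S^{-1/2}\chi$. We regard $\chi$ as a function on $\RR^4$ and consider the following functions of $(\tau,s)$:
\[
W=\int_\Sigma\chi\,d\mu,\quad E=\int_\Sigma\chi k^2\,d\mu,\quad
B_1=\int_\Sigma\chi|H|^2\,d\mu,\quad B_2=\int_\Sigma\chi|\nabla_\Sigma k|^2\,d\mu .
\]
The first variation formula, an integration by parts, and Young's inequality give
\[
\begin{aligned}
\del_sW&=\int_\Sigma(\nabla\chi\cdot H-\chi|H|^2)\,d\mu\leq-\frac12B_1+\frac{W}{2S},\\
\del_sE&=\int_\Sigma\big(2\chi k\,\Lap_\Sigma k+k^2(\nabla\chi\cdot H-\chi|H|^2)\big)\,d\mu\leq-B_2+\frac{5\e^2W}{4S},\\
\del_\tau W&=\int_\Sigma(\nabla\chi-\chi H)\cdot V\,d\mu\leq\frac\e2B_1+\frac1\e B_2+\frac{\e W}{2S}.
\end{aligned}
\]
Eliminating $B_1$ and $B_2$, we obtain
\begin{equation}\label{est:flux}
\del_\tau W+\del_sG\leq\frac{3\e}{S}\,W,\qquad\hbox{where}\quad 0\leq G:=\e W+\frac E\e\leq2\e W .
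\end{equation}
This is a conservation inequality in which area travels in the $s$-direction with speed at most $2\e$. We integrate it over the region that cannot be reached from $s=0$.

Let $W_0=2\int_{\RR^2}\chi\,dy$, which is a constant multiple of $S$, and let $F=1-|a|^{-1}$. Then
\[
W-W_0=\int_\Sigma\chi F\,d\mu\geq0,
\]
and this quantity vanishes for $\tau=0$. Define $I(\tau)=\int_{2\e\tau}^S(W-W_0)\,ds$. By (\ref{est:flux}),
\[
I'\leq\big[G-2\e(W-W_0)\big]_{s=2\e\tau}+\frac{3\e}S(I+SW_0)\leq5\e W_0+\frac{3\e}SI .
\]
Since $I(0)=0$ and $S\geq4\e$, we get $I(\tau)\leq C\e S$. So for each $\tau$ there is $s_1\in[S/2,S]$ at which $\int_\Sigma\chi F\,d\mu\leq C\e$.

By (\ref{eq:Wang}), $F$ is a nonnegative subsolution of the heat equation on $\Sigma$. Apply (\ref{eq:Huisken}) with $s_2=2S$, at the point of $\Sigma_{\tau,2S}$ lying over $y_0$. The Gaussian kernel is bounded by $C\chi/S$, so $F\leq C\e/S$ at that point. Since $y_0$ and $S\geq4\e$ were arbitrary, $F\leq C\e/s$ everywhere for $s\geq8\e$. For large $K$ this gives $F\leq\frac12$, i.e.\ $|a|\leq2$, when $s\geq K\e$. \hfill$\Box$

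\medskip
The next lemma shows that steering costs little action.

\begin{lemma}\label{le:cost}
Let $\eta(t,s)$ be as in Lemma \ref{le:linearized}(a), and suppose $|\dot\beta|\leq1$. Then $\frac{d}{ds}\A(\eta(\cdot,s))\leq38$.
\end{lemma}

\noindent{\bf Proof.} Write $L=L_{\tilde\nu}$. By (\ref{eq:psi}) and Lemma \ref{le:Cordes},
\[
\frac12\frac d{ds}\|\nabla\psi\|_2^2\leq-\int\big((L\psi)^2+(1-|\tilde\nu|^2)|\sigma|^2\big)+2\int_{\{|a|\leq3\}}|\alpha| .
\]
We have $|\alpha|\leq|L\psi|+|\sigma|$. Also $1-|\tilde\nu|^2\geq1/18$ on $\{|a|\leq3\}$, by (\ref{est:nutilde}). So the right side is at most
\begin{equation}\label{est:growth}
\int_{\{|a|\leq3\}}\Big(2|L\psi|-(L\psi)^2+2|\sigma|-\frac1{18}|\sigma|^2\Big)\leq19 .
\end{equation}
Now integrate over $t$. \hfill$\Box$

\medskip\noindent
{\bf Proof of Proposition \ref{pr:stability}.} We may assume that $\|g\|_H$ is finite. Let $\e>\|g\|_H$, and choose a path $g_\tau$ from $Id$ to $g$ as in Lemma \ref{le:delay}. Extend its stream function $k(\tau,s,y)$ to $s>0$ as in the proof of that lemma. Let $S=K\e$. Choose a smooth function $\tau:[0,3S]\to[0,1]$ with $\tau=1$ on $[0,S]$, $\tau(3S)=0$, and $|\tau'|\leq1/S$. Define
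\[
\gamma(s)=P_s\,g_{\tau(s)},\qquad\beta_0(s,x)=\tau'(s)\,k\big(\tau(s),s,\gamma(s)(x)\big).
\]
Then $\gamma(0)=g$, $\gamma(3S)=Id$, and $|\beta_0|\leq1/K\leq1/30$. By the chain rule, $s\mapsto\gamma(s)$ has the stream function $\theta+\beta_0$. For $s\leq S$ we have $\beta_0=0$. For $s\geq S$, Lemma \ref{le:delay} shows that $Z(|a|)=1$ for $\gamma(s)$. Thus $\gamma$ solves (\ref{flow}) with $\beta=\beta_0$.

Now let $\eta$ be any path from $g$ to $\phi$. Using Proposition \ref{pr:global}, let $\eta(t,s)$ solve (\ref{flow}) with
\[
\eta(t,0)=\eta(t),\qquad\beta=(1-t)\,\beta_0 .
\]
By uniqueness, $\eta(0,s)=\gamma(s)$ and $\eta(1,s)=P_s\phi$. So $\eta(\cdot,3S)$ is a path from $Id$ to $P_{3S}\phi$. By (\ref{est:ell}) and Lemma \ref{le:cost},
\[
\ell(\phi)^2-6S\,\ell(\phi)M(\phi)\leq\ell(P_{3S}\phi)^2\leq\A(\eta)+114\,S .
\]
Take the infimum over $\eta$ and let $\e\to\|g\|_H$. This gives (\ref{est:stability}) with $C_0=114K$. \hfill$\Box$

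\section{Proof of Compactness (Proposition \ref{pr:compactness})}

Throughout this section, $\eta$, $\psi$, $\ell$, $\Lambda$ and $\kappa$ are as in Proposition \ref{pr:compactness}. For each $t$, the coefficient $\nu$ and the operator $T_s$ are those of $P_s\eta(t)$. All three parts of the proposition come from a single inequality.

\begin{lemma}\label{le:master}
For every $s\geq0$ and every smooth $r(t,y)$, periodic in $y$,
\begin{equation}\label{est:master}
\|\nabla(T_s\psi-r)\|^2\geq\ell^2-\Lambda\Big(s+\int_0^1\|r(t)\|_\infty\,dt\Big).
\end{equation}
\end{lemma}

\noindent{\bf Proof.} The path $P_s\eta$ joins $Id$ to $P_s\phi$ and has stream function $T_s\psi$. Let $\hat\eta$ be the path that starts at $Id$ and has stream function $T_s\psi-r$. Let $g=\hat\eta(1)^{-1}\circ P_s\phi$. By Lemma \ref{le:Hofer}, $\|g\|_H\leq\int_0^1\|r\|_\infty dt$. The path $\hat\eta(t)\circ g$ joins $g$ to $P_s\phi$ and has the same velocity as $\hat\eta$. So Proposition \ref{pr:stability} gives
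\[
\ell(P_s\phi)^2\leq\|\nabla(T_s\psi-r)\|^2+\Lambda(P_s\phi)\int_0^1\|r\|_\infty\,dt .
\]
By Corollary \ref{co:contraction}, $\Lambda(P_s\phi)\leq\Lambda$ and $\ell(P_s\phi)^2\geq\ell^2-\Lambda s$. \hfill$\Box$

\medskip\noindent
{\bf Proof of Proposition \ref{pr:compactness}.} Part (a) is the case $s=0$ of (\ref{est:master}).

To prove (b), let $r_0$ be the periodic function with mean zero such that $\nabla^\perp r_0=u-\Pi_Nu$, and let $\delta=\|\nabla r_0\|$. We apply (\ref{est:master}) with $r=T_sr_0$ and $0<s\leq1$. By Lemma \ref{le:T}(a), the left side is at most
\[
\|\nabla(\psi-r_0)\|^2=\A(\eta)-\delta^2\leq\ell^2+\kappa-\delta^2 .
\]
By Lemma \ref{le:T}(c), $\int_0^1\|r\|_\infty dt\leq Cs^{-1/4}N^{-1/2}\delta$. Therefore
\[
\delta^2\leq\kappa+\Lambda s+C\Lambda s^{-1/4}N^{-1/2}\delta .
\]
Young's inequality and the choice $s=N^{-2/3}$ give (b).

To prove (c), we add to the linear equation a bounded term that dissipates the $L^1$-norm of the vorticity. Let $\varrho$ be an even nonnegative mollifier in $y$. For $0\leq s\leq\kappa$, let $\zeta_\varrho(t,s,y)$ solve
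\begin{equation}\label{eq:zeta}
\del_s\zeta_\varrho=L_\nu\zeta_\varrho+m(t)\,\varrho*\tanh(\varrho*\Lap\zeta_\varrho),\qquad\zeta_\varrho|_{s=0}=\psi .
\end{equation}
The last term is a smoothing, globally Lipschitz function of the periodic part of $\zeta_\varrho$. So Picard iteration gives a solution that is smooth in all variables. The difference $\zeta_\varrho-T_s\psi$ is periodic, and by the maximum principle
\begin{equation}\label{est:zeta-psi}
|\zeta_\varrho-T_s\psi|\leq s\,m(t).
\end{equation}
Since $\int_0^1m\,dt\leq1$, Lemma \ref{le:master} with $s=\kappa$ gives $\|\nabla\zeta_\varrho(\kappa)\|^2\geq\ell^2-2\Lambda\kappa$.

On the other hand, Lemma \ref{le:Cordes}(a) and the inequality $z\tanh z\geq|z|-1$ give, for each $t$,
\[
\frac12\frac d{ds}\|\nabla\zeta_\varrho\|_2^2\leq-\int Q_\nu(\zeta_\varrho)-m(t)\big(\|\varrho*\Lap\zeta_\varrho\|_1-1\big).
\]
We integrate in $t$ and $s$, and use $\|\nabla\psi\|^2\leq\ell^2+\kappa$ and $\Lambda\geq2$. This yields
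\begin{equation}\label{est:dissipation}
\frac1\kappa\int_0^\kappa\!\!\int_0^1\!\!\int\Big(Q_\nu(\zeta_\varrho)+m\,|\varrho*\Lap\zeta_\varrho|\Big)\,dy\,dt\,ds\leq\Lambda+\frac32\leq2\Lambda .
\end{equation}

The smooth coefficient $\nu$ does not depend on $\varrho$, and $\sup|\nu|<1$ on the compact set $[0,1]\times[0,\kappa]\times\TT$. By Lemma \ref{le:Cordes}(b), (\ref{est:zeta-psi}) and (\ref{est:dissipation}), the functions $\zeta_\varrho-\psi$ are therefore bounded in $L^2_{t,s}H^2_y$, uniformly in $\varrho$. Let $\varrho$ tend to the Dirac mass along a sequence for which $\zeta_\varrho$ has a weak limit $\zeta_*$. Then $\varrho*\Lap\zeta_\varrho\rightharpoonup\Lap\zeta_*$. By convexity, $\zeta_*$ satisfies (\ref{est:zeta-psi}), and it satisfies (\ref{est:dissipation}) with no mollifier.

Finally, let $\zeta=\kappa^{-1}\int_0^\kappa\zeta_*\,ds$. By Lemma \ref{le:Cordes}(c),
\[
|D^2\zeta_*|\leq C\big(|\Lap\zeta_*|+Q_\nu(\zeta_*)^{1/2}\big).
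\]
So (\ref{est:dissipation}) and the Cauchy-Schwarz inequality give
\[
\int_0^1m\,\|D^2\zeta\|_1\,dt\leq C(\Lambda+\Lambda^{1/2})\leq C\Lambda.
\]
The bound for $\|\zeta-\psi\|$ follows from (\ref{est:zeta-psi}) and Lemma \ref{le:T}(a). \hfill$\Box$

\appendix
\section{Proof of Proposition \ref{pr:global}}

We use the standard local, $L^p$ and Schauder theory of parabolic equations; see \cite{L}. As in Andrews' treatment of equations in two space variables \cite{An}, we first estimate the speed and then use an elliptic estimate at each time. In this appendix, bounds may depend on $\beta$, $S$ and the initial value $\phi_0$.

\medskip\noindent
{\bf Local existence and uniqueness.} For a periodic function $U$ that is small in $C^2$, the formulas
\[
y=q-\tfrac12\nabla^\perp U(q),\qquad y'=q+\tfrac12\nabla^\perp U(q)
\]
define an area-preserving map $\Gamma_U:y\mapsto y'$. Every path that starts at $Id$ and has a periodic stream function takes this form for a short time. If $U$ depends on $s$, differentiation at fixed $y$ shows that $s\mapsto\Gamma_U$ has the stream function whose value at $y'$ is $\del_sU(q)$.

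With $\phi=\Gamma_U\circ\phi_0$, equation (\ref{flow}) thus becomes a scalar equation
\[
\del_sU={\mathcal G}(s,q,\nabla U,D^2U),\qquad U|_{s=0}=0,
\]
with ${\mathcal G}$ smooth. By Lemma \ref{le:hdot}, the principal part of its linearization at $U=0$ is $L_{\tilde\nu}$, which is elliptic by (\ref{est:nutilde}). So there is a unique smooth solution for a short time, and it depends smoothly on parameters. It remains to show that a smooth solution on $[0,S_*)$, with $S_*\leq S$, has all its derivatives bounded.

\medskip\noindent
{\bf A Lipschitz bound.} On the open set where $|a|>3$ we have $h=\theta$, so the graph moves there by mean curvature and (\ref{eq:Wang}) holds. By the maximum principle, $|a|$ never exceeds the larger of $3$ and its initial maximum. Hence $D\phi$ and $D\xi$ are bounded. By (\ref{est:nutilde}), we also have $|\tilde\nu|\leq\lambda$ for some $\lambda<1$.

\medskip\noindent
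{\bf H\"older continuity of $D\xi$.} Write $\alpha(v)$ and $\sigma(v)$ for the quantities in (\ref{def:L}) formed from a periodic function $v$. Consider the two operators
\[
\alpha(v)\mapsto\sigma(v)\quad\hbox{on }\TT,\qquad
\del_sv-\alpha(v)\mapsto\sigma(v)\quad\hbox{on }(0,S_*)\times\TT,
\]
where $v|_{s=0}=0$ in the second. Their Fourier multipliers have modulus at most one, so both have norm at most one on $L^2$. Both are bounded on $L^4$. By the Riesz-Thorin theorem, there is $p>2$ such that both have norm less than $1/\lambda$ on $L^p$.

By (\ref{eq:h-xi}), we have $\del_sh-\alpha(h)=\re(\tilde\nu\,\sigma(h))+O(1)$. Subtract from $h$ the solution of $\del_sv=\alpha(v)$ with the same smooth initial value. We can then absorb the term $\tilde\nu\,\sigma(h)$, and we find that $\del_sh$ and $D^2h$ are bounded in $L^p((0,S_*)\times\TT)$. Since $p>2$, it follows that $\|\nabla h(s)\|_p$ is bounded. Hence $\del_s\xi=-D\xi\,\nabla^\perp h$ is bounded in $L^p(\TT)$, uniformly in $s$.

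For each $s$, the second equation in (\ref{eq:h-xi}) now shows that $\alpha(\xi_j)+\re(\tilde\nu\,\sigma(\xi_j))$ is bounded in $L^p(\TT)$. Absorbing once more, we see that $\xi-Id$ is bounded in $W^{2,p}(\TT)$. It is also Lipschitz in $s$ with values in $L^p(\TT)$. By interpolation and the Sobolev embedding, $D\xi$ is uniformly H\"older continuous in $(s,y)$.

\medskip\noindent
{\bf Higher derivatives.} The second equation in (\ref{eq:h-xi}) is uniformly parabolic, and it has the same scalar principal part for both components. Its coefficients and right side are smooth functions of $(s,\xi,D\xi)$, so they are H\"older continuous. Repeated application of the Schauder estimates bounds all derivatives of $\xi$, and hence of $\phi$. The solution therefore extends smoothly to $s=S_*$, and beyond if $S_*<S$. Smooth dependence on parameters on $[0,S]$ follows from the local statement. \hfill$\Box$

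\end{document}
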